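# Infinite sumsets in the integers with at most two prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an infinite set of primes in which the average of any two elements has at most two prime factors. We also find sequences $p_1<c_1<p_2<c_2<\cdots$ such that $p_i+c_j$ is prime for $i\le j$ and has at most two prime factors for $i>j$. These are unconditional approximations, in the sense of Chen's theorem, to the conjecture that the primes contain an infinite sumset.

## 1. Introduction

Erdős asked for density analogues of Hindman's finite sums theorem. For sets $A\subset\mathbb N$ of positive density, this problem is now well understood. Such a set contains a sum $B+C$ of two infinite sets [MRR]. For each $k$, it contains a shift of all sums of at most $k$ distinct elements of an infinite set [KMRR1, KMRR2]. Hernández, Kousek and Radić [HKR] obtained optimal versions with unboundedly many summands. Arbitrary countable abelian groups are treated in [AJS, LS].

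For the primes, even the case of two summands is open [KMRR3, TZ]. The best previous results are the following.

* **Conditional results.** Assuming the prime tuples conjecture, Granville [Gr] found an infinite set of primes whose pairwise averages are prime. Under the same assumption, Tao and Ziegler [TZ] found an infinite set of primes with $p+p'+1$ prime for all $p\ne p'$.
* **Finite sets.** Balog [Ba] proved the analogues for arbitrarily large finite sets unconditionally.
* **Half of a sumset.** Tao and Ziegler [TZ] proved unconditionally that there are increasing sequences with $b_i+c_j$ prime for all $i<j$. Their theorem gives no information for $i>j$.
* **Almost primes.** Sieves make $k$ admissible linear forms simultaneously have $O(\log k)$ prime factors each [HB]. A greedy construction therefore gives only sumsets on which the bound for the number of prime factors grows.

To my knowledge, it was not known for any fixed $r$ that the integers with at most $r$ prime factors contain a sum of two infinite sets. We prove this for $r=2$.

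Let $\mathcal P_2$ be the set of squarefree $m>1$ that have at most two prime factors, each greater than $m^{1/8}$.

**Theorem 1.** *Let $a\ge1$ and $b$ be coprime integers. There is an infinite set $B\subset\mathbb N$ such that $an+b$ is prime for all $n\in B$, and $n+n'+1\in\mathcal P_2$ for all distinct $n,n'\in B$.*

Three cases are worth stating.

* For $(a,b)=(2,1)$: there is an infinite set of primes with $(p+p')/2\in\mathcal P_2$ for all its elements $p,p'$.
* For $(a,b)=(1,0)$: there is an infinite set of primes with $p+p'+1\in\mathcal P_2$ whenever $p\neq p'$.
* For $(a,b)=(1,1)$: the set $\mathcal P_2-1$ contains all sums of one or two distinct elements of an infinite set. This is the case $k=2$ of the finite sums theorem for $\mathcal P_2$.

The next theorem completes the Tao–Ziegler half sumset to a full one.

**Theorem 2.** *There are positive integers $p_1<c_1<p_2<c_2<\cdots$, with every $p_i$ prime, such that $p_i+c_j$ is prime for $i\le j$ and lies in $\mathcal P_2$ for $i>j$.*

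**Corollary 3.** *For every $r\ge2$, the set of products of exactly $r$ distinct primes contains $\{x+y+t:x,y\in B,\ x\ne y\}$ for some infinite $B\subset\mathbb N$ and some $t\in\mathbb N$. In particular, it contains a sum of two infinite sets.*

*Proof.* By Theorem 1 and Ramsey's theorem, there are $i\in\{1,2\}$ and an infinite set $B_0$ such that all the numbers $n+n'+1$, for distinct $n,n'\in B_0$, lie in $\mathcal P_2$ and have exactly $i$ prime factors. Let $t$ be a product of $r-i$ distinct primes. After discarding finitely many elements of $B_0$, these numbers are coprime to $t$. Take $B=tB_0$. ∎

Thus $r=1$ is the only remaining case. We do not settle it.

**Method.** The induction in [KMRR2, HKR] adds one element at a time while keeping a cylinder set of positive measure. We construct, by sieve methods, a measure for which this induction works in $\mathcal P_2$.

As in [TZ], we use products of Maynard–Tao weights [May, Po] over blocks of candidate elements and pass to a limit measure. We add two things.

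1. Each block is *sampled from the sieve measure attached to the earlier blocks*. The candidates then have the same statistics as the limit measure itself.
2. Any fixed positive proportion of a large block produces an element of $\mathcal P_2$ with probability *close to 1*.

The second point needs a minorant for $\mathcal P_2$ whose two-point correlations can be evaluated asymptotically. We combine Richert's weights [Ri] with Kloosterman sums, an idea used for almost primes in short intervals by Mikawa [Mi] and Matomäki [Mat]. Second moments under Maynard–Tao weights also appear in [BFM, McG].

## 2. From sieve measures to sumsets

Fix $a,b$ as in Theorem 1. Put
$$L_0(n)=an+b,\qquad L_h(n)=n+h+1\quad(h>|b|).$$
These forms are pairwise nonproportional. Let $H$ be a finite set of integers greater than $|b|$. Call a class $r\bmod W$ *admissible for $H$* if $W$ is squarefree, $W$ is divisible by every prime $p\le |H|+1$, and $(L_h(r),W)=1$ for all $h\in H\cup\{0\}$.

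All the number theory is contained in the following proposition, proved in Sections 3–7.

**Proposition 4.** *There are constants $c_0,C_0>0$, integers $k_1,k_2,\dots$, and numbers $\theta(j,k)\ge 1/k$ for $k\ge k_j$, with the following property.*

*Let $H_1,\dots,H_J$, with $J\ge0$, be disjoint finite sets of integers greater than $|b|$, with $|H_j|\ge k_j$. Put $\theta_j=\theta(j,|H_j|)$. Let $r\bmod W$ be admissible for $\bigcup H_j$, and let $\varepsilon>0$. Then there is a probability measure $\mathbf P$ on the integers $n>1/\varepsilon$ with $n\equiv r\pmod W$, with all atoms at most $\varepsilon$, such that:*

*(a) $\mathbf P(L_0(n)\text{ is prime})\ge c_0$.*

*(b) If $S\subset H_j$ and $|S|\ge|H_j|/j$, then $\mathbf P(L_h(n)\in\mathcal P_2\text{ for some }h\in S)\ge1-1/j$.*

*(c) For distinct $h,h'\in H_j$,*
$$\tfrac12\theta_j\le\mathbf P(L_h(n)\text{ is prime})\le2\theta_j,\qquad \mathbf P(L_h(n),L_{h'}(n)\text{ are prime})\le C_0\theta_j^2 .$$

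Define the *pattern* $\pi(n)=(\pi(n)_h)_h$ of an integer $n$ by setting $\pi(n)_h=1$ if $L_h(n)$ is prime, $\pi(n)_h=2$ if $L_h(n)$ is a composite element of $\mathcal P_2$, and $\pi(n)_h=0$ otherwise.

### Construction of the blocks

We construct finite sets $H_1,H_2,\dots$ and classes $r_J\bmod W_J$. Write $H_{<J}=\bigcup_{j<J}H_j$. We maintain the following conditions:

* $W_J$ is the product of the primes up to $|H_{<J}|+|H_J|+2$;
* $2r_J+1$ and all $L_h(r_J)$ with $h\in H_{<J}\cup\{0\}$ are coprime to $W_J$;
* $H_J\subset r_J+W_J\mathbb Z$.

Start with $W_0=2$ and any $r_0$ for which $ar_0+b$ is odd.

At stage $J$, first choose the size $k\ge k_J$ of $H_J$. By Chebyshev's inequality we can take $k$ so large that, for every distribution on $\{0,1,2\}^{H_{<J}\cup\{0\}}$, the empirical distribution of $k$ independent samples is within $1/J$ of it in total variation with probability at least $1/2$. This choice determines $W_J$.

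Next choose $r_J$. For $p\mid W_{J-1}$ take $r_J\equiv r_{J-1}\pmod p$. This is allowed because $L_h(r_{J-1})\equiv2r_{J-1}+1\pmod p$ for $h\in H_{J-1}$. Every other prime $p\mid W_J$ exceeds $|H_{<J}|+2$, which bounds the number of forbidden classes modulo $p$. So $r_J$ exists, and it is admissible for $H_{<J}$.

Apply Proposition 4 to $H_1,\dots,H_{J-1}$ and $r_J\bmod W_J$. Take $\varepsilon<1/(2k^2)$ so small that $1/\varepsilon$ exceeds $|b|$ and all elements of $H_{<J}$. Draw $k$ independent samples from $\mathbf P$. With positive probability they are distinct, and their patterns on $H_{<J}\cup\{0\}$ have empirical distribution within $1/J$ of the distribution under $\mathbf P$. Let $H_J$ be such a sample.

### The limit measure

For the rest of this section let $H=\bigcup_{j\ge1}H_j$ and $\mathcal X=\{0,1,2\}^{H\cup\{0\}}$. Put
$$\rho_J=\frac1{|H_J|}\sum_{n\in H_J}\delta_{\pi(n)} .$$
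By compactness, $\rho_J$ converges weakly to a probability measure $\rho$ on $\mathcal X$ along an infinite set $\mathcal J$ of indices. The sets $P_h=\{x:x_h=1\}$ and $Q_h=\{x:x_h\ne0\}$ are clopen. Hence (a)–(c) pass to the limit:
$$\rho(P_0)\ge c_0,\qquad \rho\Big(\bigcup_{h\in S}Q_h\Big)\ge1-\frac1j\quad\text{if }S\subset H_j,\ |S|\ge\frac{|H_j|}j,\tag{1}$$
$$\tfrac12\theta_j\le\rho(P_h)\le2\theta_j,\qquad\rho(P_h\cap P_{h'})\le C_0\theta_j^2\quad\text{for distinct }h,h'\in H_j.\tag{2}$$

**Lemma 5.** *Let $U\subset\mathcal X$ be clopen and $E\subset\mathcal X$ be Borel, both of positive measure. Then infinitely many $h\in H$ satisfy $\pi(h)\in U$ and $\rho(E\cap Q_h)>0$.*

*Proof.* For large $j\in\mathcal J$, the set $S=\{h\in H_j:\pi(h)\in U\}$ satisfies $|S|/|H_j|=\rho_j(U)\ge1/j$, and also $1/j<\rho(E)$. By (1), the union of the $Q_h$ with $h\in S$ meets $E$ in positive measure. ∎

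**Proof of Theorem 1.** Let $U_0=P_0$. Given a clopen set $U_{i-1}$ of positive measure, apply Lemma 5 with $U=E=U_{i-1}$. We obtain $n_i\in H$, larger than all earlier choices, such that $\pi(n_i)\in U_{i-1}$ and $U_i=U_{i-1}\cap Q_{n_i}$ has positive measure.

Since $\pi(n_j)\in P_0$, the number $an_j+b$ is prime. Since $\pi(n_j)\in Q_{n_i}$ for $i<j$, we have $n_i+n_j+1\in\mathcal P_2$. ∎

**Proof of Theorem 2.** Take $a=b=1$. For clopen $V$ put
$$\phi_{j,V}=\frac1{\theta_j|H_j|}\sum_{h\in H_j,\ \pi(h)\in V}1_{P_h}.$$
By (2) and $\theta_j|H_j|\ge1$, we have $\|\phi_{j,V}\|_{L^2(\rho)}^2\le C_0+2$. There are countably many clopen sets. After thinning $\mathcal J$, we may therefore assume that $\phi_{j,V}$ converges weakly in $L^2(\rho)$ to some $\phi_V\ge0$, for every $V$.

For clopen $U,V$ define $\kappa(U,V)=\int_U\phi_V\,d\rho$. By (2),
$$\tfrac12\rho(V)\le\kappa(\mathcal X,V)\le2\rho(V).$$
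Suppose that $\kappa(U,V)>0$. We claim:

(i) infinitely many $h\in H$ satisfy $\pi(h)\in V$ and $\kappa(U\cap P_h,V)>0$;

(ii) infinitely many $c\in H$ satisfy $\pi(c)\in U$ and $\kappa(U,V\cap Q_c)>0$.

For (i), note that $\int_U\phi_V\phi_{j,V}\,d\rho\to\int_U\phi_V^2\,d\rho>0$. Expanding $\phi_{j,V}$ gives a suitable $h\in H_j$ for every large $j\in\mathcal J$.

For (ii), the function $\kappa(U,\cdot)$ is finitely additive on clopen sets and lies between $0$ and $2\rho$. So it extends to a measure $\psi\,d\rho$. Both $U$ and $E=V\cap\{\psi>0\}$ have positive measure, and Lemma 5 applies.

Start with $(U,V)=(\mathcal X,P_0)$ and apply (i) and (ii) alternately, each time replacing $(U,V)$ by the new pair. This gives elements $h_1,c_1,h_2,c_2,\dots$, which may be taken to grow as fast as we like. Put $p_i=h_i+1$. Then $\pi(h_i)\in P_0$, so $p_i$ is prime. For $i\le j$ we have $\pi(c_j)\in P_{h_i}$, so $p_i+c_j$ is prime. For $i>j$ we have $\pi(h_i)\in Q_{c_j}$, so $p_i+c_j\in\mathcal P_2$. ∎

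## 3. Notation and classical tools

From now on $X\to\infty$. Put
$$\delta=10^{-4},\qquad N=X^{1+3\delta},\qquad \mathcal D=\{su:\ s,u\in\mathbb N,\ s\le X^{1/9},\ su^2\le X\}.$$
Every element of $\mathcal D$ is at most $X^{5/9}$. Fix a smooth $\Phi\ge0$ supported in $[1,2]$ with $\int\Phi=1$.

We write $e(x)=e^{2\pi ix}$, $\log_Xd=\log d/\log X$, and $(1*\lambda)(m)=\sum_{d\mid m}\lambda(d)$. The least prime factor of $m$ is $P^-(m)$, with $P^-(1)=\infty$. Euler's constant is $\gamma$. Besides Mertens' estimates, we use four standard results.

**Weil's bound** (see [IK, Chapters 11–12]). Completing the sum and applying Weil's estimate gives, for integers $A$ and $Q\ge1$ and any interval $I$,
$$\sum_{m\in I,\ (m,Q)=1}e(A\bar m/Q)\ll_\varepsilon Q^{1/2+\varepsilon}+\frac{(A,Q)\,|I|}{Q}.\tag{3}$$

**The Bombieri–Vinogradov theorem** [IK, Chapter 17]. For every $A$,
$$\sum_{q\le x^{1/3}}\ \max_{(c,q)=1}\ \max_{2\le y\le x}\Big|\pi(y;q,c)-\frac{\operatorname{li}y}{\varphi(q)}\Big|\ll_A\frac x{(\log x)^A}.$$

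For the two sieve results, let $\mathcal Q$ be any set of primes below $z$, and put $V(\mathcal Q)=\prod_{p\in\mathcal Q}(1-1/p)$. *Sieve weights of level $Y$* are real sequences $\lambda^\pm$ with $|\lambda^\pm|\le1$ and $\lambda^\pm(1)=1$, supported on squarefree $d\le Y$ composed of primes in $\mathcal Q$, such that
$$(1*\lambda^-)(m)\le1[m\text{ has no prime factor in }\mathcal Q]\le(1*\lambda^+)(m).$$

**The fundamental lemma** [IK, Lemma 6.3]. For $s\ge2$ there are sieve weights of level $z^s$ with $\sum_d\lambda^\pm(d)/d=(1+O(e^{-s}))V(\mathcal Q)$. The implied constant is absolute.

**The linear sieve** [FI, Chapters 11–12]. For $Y\ge z^2$, the Rosser–Iwaniec weights of level $Y$ are supported on products of primes $p_1>\dots>p_r$ satisfying
$$p_1\cdots p_{i-1}p_i^2\le Y\qquad(1\le i\le r).\tag{4}$$
As $z\to\infty$, uniformly in $\mathcal Q$, they satisfy
$$\sum_d\frac{\lambda^+(d)}d\le\Big(\frac{2e^\gamma}3+o(1)\Big)V(\mathcal Q)\quad\text{if }Y=z^3,$$
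$$\sum_d\frac{\lambda^-(d)}d\ge\Big(\frac{e^\gamma\log3}2-o(1)\Big)V(\mathcal Q)\quad\text{if }Y=z^4.$$

Condition (4) implies Iwaniec's *factorization property*: if $Y=Y'Y''$ with $Y',Y''\ge1$, then every $d$ in the support equals $d'd''$ with $d'\le Y'$ and $d''\le Y''$. Indeed, if $p_1\cdots p_{i-1}=d'd''$ has been factored in this way, then $(d'p_i)(d''p_i)\le Y'Y''$, so $p_i$ fits into one of the two factors.

## 4. A correlation estimate

**Lemma 6.** *Fix distinct integers $v_1,v_2$. Let $q\le X^\delta$ and $r\in\mathbb Z$. Let $\alpha_1,\alpha_2$ be sequences bounded by $1$ and supported on elements of $\mathcal D$ coprime to $q$. Then*
$$\sum_{(d_1,d_2)=1}\alpha_1(d_1)\alpha_2(d_2)\Bigg(\sum_{\substack{n\equiv r\ (q)\\ d_1\mid n+v_1,\ d_2\mid n+v_2}}\Phi\Big(\frac nN\Big)-\frac N{qd_1d_2}\Bigg)\ll\frac NqX^{-\delta/3}.$$

*Proof.* Split $d_1$ and $d_2$ into dyadic ranges. By symmetry we may assume that the range of $d_1$ is not above that of $d_2$. Write $m=d_1$ and $d=d_2$. Fix a factorization $d=su$ as in the definition of $\mathcal D$ for each $d$, and split $s,u$ dyadically. This gives $X^{o(1)}$ pieces with $m\in[M,2M)$, $s\in[S,2S)$ and $u\in[U,2U)$, where
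$$M\le4SU,\qquad S\le X^{1/9},\qquad SU^2\le X.\tag{5}$$

*Poisson summation.* Put $\Delta=v_1-v_2$. For each $d$ choose an integer $c_d$ with $c_d\equiv\Delta\pmod d$ and $c_d\equiv r+v_1\pmod q$. The conditions on $x=n+v_1$ are $m\mid x$ and $x\equiv c_d\pmod{qd}$. With $g(x)=\Phi((x-v_1)/N)$, the inner sum equals
$$\frac1{qdm}\sum_{\ell\in\mathbb Z}\hat g\Big(\frac\ell{qdm}\Big)e\Big(\frac{\ell c_d\bar m}{qd}\Big).$$
The term $\ell=0$ is $N/(qdm)$. Put $K=MSU\,X^{-1-\delta}$. Since $|\ell|N/(qdm)\ge X^\delta|\ell|/(8K)$, the rapid decay of $\hat\Phi$ shows that the terms with $|\ell|>K$ contribute $O(1)$ in total. We may thus assume $K\ge1$.

To separate the variables, use
$$\frac1m\,\hat g\Big(\frac\ell{qdm}\Big)=\int_0^{3N/M}g(my)\,e\Big(-\frac{\ell y}{qd}\Big)\,dy.$$
The remaining contribution is then $\ll N(qMSU)^{-1}\sup|T|$, where
$$T=\sum_{m,u}\alpha(m)\sum_s\sum_{0<|\ell|\le K}\beta(s,u,\ell)\,1_{(m,qsu)=1}\,e\Big(\frac{\ell c_{su}\bar m}{qsu}\Big)$$
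and the supremum is over coefficients $\alpha,\beta$ bounded by $1$. It suffices to prove $|T|^2\ll(MSU)^2X^{-\delta+o(1)}$.

*Cauchy–Schwarz.* Applying it in the variables $m,u$ gives
$$|T|^2\ll MU\sum_u\sum_{s,s',\ell,\ell'}\Big|\sum_{\substack{M\le m<2M\\(m,Q)=1}}e(A\bar m/Q)\Big|,$$
where $Q=quss'$ and $A=\ell c_{su}s'-\ell'c_{s'u}s$.

There are $\ll KSX^{o(1)}$ quadruples with $\ell s'=\ell's$. For these we bound the inner sum by $O(M)$. For the other quadruples, the congruence
$$A\equiv\Delta(\ell s'-\ell's)\pmod{uss'}$$
gives $(A,Q)\ll qKS$. By (3), the inner sum is then $\ll X^{o(1)}(qU)^{1/2}S+MK/(SU)$. Therefore
$$\frac{|T|^2}{(MSU)^2}\ll X^{o(1)}\Big(\frac KS+\frac{K^2(qU)^{1/2}S}M+\frac{K^3}{SU}\Big).$$
By (5), the three terms satisfy
$$\frac KS\ll SU^2X^{-1-\delta}\le X^{-\delta},$$
$$\frac{K^2(qU)^{1/2}S}M\ll q^{1/2}S^{9/4}(SU^2)^{7/4}X^{-2-2\delta}\le X^{-3\delta/2},$$
$$\frac{K^3}{SU}\ll(SU)^5X^{-3}\le X^{-2/9}.$$
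This proves the lemma. ∎

## 5. A minorant supported on $\mathcal D$

For $\Lambda=1*\lambda$ with $\lambda$ finitely supported, write $\mathsf M(\Lambda)=\sum_d\lambda(d)/d$. Let $\mathcal C_\eta$ be the class of functions $1*\lambda$ where $\lambda$ is real, $|\lambda|\le1$, and $\lambda$ is supported on squarefree $d\in\mathcal D$ with $P^-(d)\ge X^\eta$.

**Lemma 7.** *Fix $0<\eta\le\delta/16$. For large $X$ there is $\Lambda_\star\in\mathcal C_\eta$ such that:*

*(i) if $1<m\le X^{1+4\delta}$ is squarefree, $P^-(m)\ge X^\eta$ and $\Lambda_\star(m)>0$, then $m\in\mathcal P_2$;*

*(ii) $\mathsf M(\Lambda_\star)\ge e^\gamma\eta/20$.*

*Proof.* Put $z=X^{5/36}$. Let $\lambda^-$ be the lower linear sieve weights of level $z^4=X^{5/9}$ for the primes in $[X^\eta,z)$. For primes $z\le p\le X^{1/2-\delta}$ put
$$v(p)=1-2\log_Xp,\qquad Y_p=\min(X^{5/9}/p,\ X/p^2),$$
and put $v(p)=0$ for all other primes. Note that $X^\eta<Y_p^{1/3}\le z$. Let $\lambda_p^+$ be the upper linear sieve weights of level $Y_p$ for the primes in $[X^\eta,Y_p^{1/3})$. Define
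$$\Lambda_\star(m)=(1-14\delta)(1*\lambda^-)(m)-\sum_{p\mid m}v(p)\,(1*\lambda_p^+)(m).$$

*Support.* The divisors that occur are $d$ with $\lambda^-(d)\ne0$, and $pd$ with $\lambda_p^+(d)\ne0$. They are squarefree and distinct, so all coefficients are bounded by $1$. They lie in $\mathcal D$ for the following reasons.

* For $\lambda^-$, use the factorization property with $X^{5/9}=X^{1/9}\cdot X^{4/9}$. It gives $d=su$ with $s\le X^{1/9}$ and $u\le X^{4/9}$.
* If $p\le X^{4/9}$, use it with $Y_p=X^{1/9}\cdot(X^{4/9}/p)$, and put $p$ into $u$.
* If $p>X^{4/9}$, take $u=p$ and $s=d\le X/p^2<X^{1/9}$.

Hence $\Lambda_\star\in\mathcal C_\eta$.

*Proof of (i).* We always have $1*\lambda_p^+\ge0$. If $P^-(m)<z$, then $(1*\lambda^-)(m)\le0$, so $\Lambda_\star(m)\le0$. Thus $P^-(m)\ge z>m^{1/8}$, and
$$\Lambda_\star(m)=1-14\delta-\sum_{p\mid m}v(p).$$
For every $p\ge z$ we have $v(p)\ge\max(0,1-2\log_Xp-2\delta)$. Three prime factors of $m$ would contribute at least $3-2(1+4\delta)-6\delta=1-14\delta$ to the sum. So $m$ has at most two prime factors.

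*Proof of (ii).* The linear sieve and Mertens' estimates give
$$\frac{\mathsf M(\Lambda_\star)}{2e^\gamma\eta}\ge(1-14\delta)\frac95\log3-\int_{5/36}^{4/9}\frac{1-2t}{t(5/9-t)}\,dt-\int_{4/9}^{1/2}\frac{dt}t-o(1).$$
The first integrand has antiderivative $\frac95\log\frac t{5/9-t}+2\log(5/9-t)$. The two integrals therefore equal $\frac95\log12-2\log\frac{15}4$ and $\log\frac98$. Apart from the $o(1)$, the right side is
$$\frac15\log\frac{5^{10}}{2^{23}}-14\delta\cdot\frac95\log3>0.0303-0.0028>\frac1{40}.\qquad∎$$

## 6. Independence of divisor sums

Fix a finite set $H$ of integers greater than $|b|$ and an admissible class $r\bmod W$. Put $H^*=H\cup\{0\}$. Implied constants may depend on these data. Call a quantity *negligible* if it is $O_A((\log X)^{-A})$ for every $A$.

We first remove the small primes. Let $w=\exp((\log\log X)^2)$. For $p\mid W$, let $\Omega_p$ consist of all classes modulo $p$ other than $r$. For $p\nmid W$, let it consist of the roots modulo $p$ of the forms $L_h$, $h\in H^*$. In both cases $\Omega_p$ contains all these roots, $|\Omega_p|<p$, and $|\Omega_p|=O(1)$. Put
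$$\mathcal R=\{n:\ n\bmod p\notin\Omega_p\text{ for all }p\le w\},\qquad\mathfrak S=\prod_{p\le w}\Big(1-\frac{|\Omega_p|}p\Big),$$
$$V_w=\prod_{p\le w}\Big(1-\frac1p\Big),\qquad B_X=V_w\log X,\qquad\langle F\rangle=\frac1{N\mathfrak S}\sum_{n\in\mathcal R}\Phi\Big(\frac nN\Big)F(n).$$
Note that $\mathfrak S\gg(\log w)^{-O(1)}$.

A *divisor sum of level $Y$* is a function $1*\lambda$, where $\lambda$ is real, $|\lambda(d)|\ll\tau(d)^{O(1)}$, and $\lambda$ is supported on squarefree $d\le Y$ with $P^-(d)>w$. A *long divisor sum of level $Y$* is defined in the same way, with "$d\le Y$" replaced by "$d=d^\flat d^\sharp$ for some $d^\flat\le Y$ and $d^\sharp\in\mathcal D$".

**Lemma 8.** *Let $\Lambda_h$, $h\in H^*$, be divisor sums whose levels have product at most $X^{\delta/2}$.*

*(i) Up to a negligible error,*
$$\Big\langle\prod_h\Lambda_h(L_h)\Big\rangle=\prod_h\mathsf M(\Lambda_h).$$
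*This remains true if one or two of the $\Lambda_h$ with $h\in H$ are long.*

*(ii) For $g\in H^*$, up to a negligible error,*
$$\Big\langle1[L_g\text{ is prime}]\prod_{h\ne g}\Lambda_h(L_h)\Big\rangle=\varpi_g\prod_{h\ne g}\mathsf M(\Lambda_h),$$
*where $\varpi_g$ does not depend on the $\Lambda_h$, and $B_X\varpi_g\to1/(1+3\delta)$.*

*Proof.* By linearity we may assume that all the coefficients $\lambda_h$ are nonnegative. Put $R=\lceil(\log\log X)^2\rceil$. By the Bonferroni inequalities, $1_{\mathcal R}(n)$ lies between the two sums
$$\sum_{q_0}\mu(q_0)\,1[n\bmod p\in\Omega_p\text{ for all }p\mid q_0],\tag{6}$$
where $q_0$ runs over products of at most $2R$, respectively $2R+1$, distinct primes up to $w$. So it suffices to prove the formulas with $1_{\mathcal R}$ replaced by either sum.

We have $q_0\le w^{2R+1}=X^{o(1)}$, and each $q_0$ involves $\tau(q_0)^{O(1)}$ residue classes. Also, whenever $0\le t_p\ll1/p$,
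$$\Big|\sum_{q_0}\mu(q_0)\prod_{p\mid q_0}t_p-\prod_{p\le w}(1-t_p)\Big|\le e^{-R}\prod_{p\le w}(1+et_p),\tag{7}$$
and the right side is negligible.

Expand each $\Lambda_h(L_h(n))$ as a sum over $d_h\mid L_h(n)$. For large $X$, no prime above $w$ divides $a$ or two of the numbers $L_h(n)$. So only pairwise coprime tuples $(d_h)$ contribute.

(i) Fix a factorization $d_h=d_h^\flat d_h^\sharp$ for each divisor in a long sum. Now fix $q_0$, a class modulo $q_0$, the $d_h$ in the ordinary sums, and the $d_h^\flat$ in the long sums. These data confine $n$ to one class modulo some $q\le X^\delta$. Each $q$ arises in $X^{o(1)}$ ways, and all coefficients are at most $X^{o(1)}$.

Apply Lemma 6 to the remaining variables $d_h^\sharp$, which are coprime to $q$ and to each other. If there are fewer than two long sums, take the unused $\alpha_i$ to be supported at $1$. The total error is $\ll NX^{-\delta/3+o(1)}$, and the main term is
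$$N\Big(\sum_{q_0}\mu(q_0)\prod_{p\mid q_0}\frac{|\Omega_p|}p\Big)\sum_{(d_h)\text{ pairwise coprime}}\ \prod_h\frac{\lambda_h(d_h)}{d_h}.$$
Dropping the coprimality condition changes the last sum by $\ll(\log X)^{O(1)}\sum_{p>w}p^{-2}$, which is negligible. Now apply (7).

(ii) Write $L_g(n)=un+v$ and $\mathcal I=\int\Phi(x)\,dx/\log L_g(Nx)$. Define $E(q,c)$ by
$$\sum_{n\equiv c\ (q)}\Phi\Big(\frac nN\Big)1[L_g(n)\text{ is prime}]=1_{(L_g(c),q)=1}\frac{uN\mathcal I}{\varphi(uq)}+E(q,c).$$
For each fixed $C$, the quantity $N^{-1}\sum_{q\le X^\delta}\tau(q)^C\max_c|E(q,c)|$ is negligible. This follows from Bombieri–Vinogradov, partial summation, and Cauchy–Schwarz with the trivial bound $E(q,c)\ll N/q$.

Put $\epsilon_p=1$ if $p\nmid u$ and $\epsilon_p=0$ otherwise. The main term of our expansion is
$$\frac{uN\mathcal I}{\varphi(u)}\Big(\sum_{q_0}\mu(q_0)\prod_{p\mid q_0}\frac{|\Omega_p|-\epsilon_p}{p-\epsilon_p}\Big)\sum_{(d_h)\text{ pairwise coprime}}\ \prod_{h\ne g}\frac{\lambda_h(d_h)}{\varphi(d_h)}.$$
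Here $d_h/\varphi(d_h)=1+O(w^{-1}\log X)$, and coprimality can be dropped as before. Finally,
$$\frac u{\varphi(u)}\prod_{p\le w}\frac{p-|\Omega_p|}{p-\epsilon_p}=\frac{\mathfrak S}{V_w}.$$
So (7) gives the claim with $\varpi_g=\mathcal I/V_w$. ∎

## 7. Proof of Proposition 4

The next two lemmas are versions of standard computations from [May, Po]. For a smooth compactly supported $f:[0,\infty)\to\mathbb R$, put
$$\Lambda_f(m)=\sum_{d\mid m,\ P^-(d)>w}\mu(d)f(\log_Xd).$$
If $f$ and $g$ are supported in $[0,\sigma]$ and $[0,\sigma']$, then $\Lambda_f\Lambda_g$ is a divisor sum of level $X^{\sigma+\sigma'}$.

**Lemma 9.** *For fixed $f,g$, we have $B_X\mathsf M(\Lambda_f\Lambda_g)\to\int_0^\infty f'g'$.*

*Proof.* For $t\ge0$ write $f(t)=\int\tilde f(\xi)e^{-(1+i\xi)t}d\xi$ with $\tilde f$ rapidly decreasing, and likewise for $g$. Put $u=(1+i\xi)/\log X$ and $v=(1+i\xi')/\log X$. Then
$$\mathsf M(\Lambda_f\Lambda_g)=\iint\tilde f(\xi)\tilde g(\xi')\prod_{p>w}\big(1-p^{-1-u}-p^{-1-v}+p^{-1-u-v}\big)\,d\xi\,d\xi'.$$
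The product is $O(\log^3X)$, so we may restrict to $|\xi|,|\xi'|\le(\log X)^{1/2}$. In this range $(|u|+|v|)\log w\to0$. The simple pole of $\zeta$ then gives $\prod_{p>w}(1-p^{-1-s})\sim s/V_w$ for $s=u,v,u+v$. Hence the product in the integral is asymptotic to $uv/((u+v)V_w)$, uniformly. It follows that
$$B_X\mathsf M(\Lambda_f\Lambda_g)\to\iint\tilde f(\xi)\tilde g(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'=\int_0^\infty f'g'.\qquad∎$$

A *profile of size $\sigma$* is a symmetric function $F$ on $[0,\infty)^k$ that is a finite sum of products $f_1(t_1)\cdots f_k(t_k)$. In each product, $f_l$ must be real, smooth and supported in some $[0,\sigma_l]$, with $\sum_l\sigma_l\le\sigma$. For $i=0,1,2$ put
$$I_i(F)=\int\big(\partial_{i+1}\cdots\partial_kF(0,\dots,0,t_{i+1},\dots,t_k)\big)^2\,dt_{i+1}\cdots dt_k.$$

**Lemma 10.** *Let $\sigma,\varepsilon>0$. For every sufficiently large $k$ there is a profile of size $\sigma$ in $k$ variables with $I_0=1$, $kI_1\ge1/\varepsilon$ and $I_2\le(1+\varepsilon)I_1^2$.*

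*Proof.* Let $t_*=k^{-1}(\log k)^{-3/2}$. Let $g(t)=c/t$ on $[t_*,\sigma/2]$ and $g=0$ elsewhere, with $c>0$ chosen so that $\int g^2=1$. As $k\to\infty$ we have $c^2\sim t_*$, and so
$$k\int tg(t)^2dt\sim(\log k)^{-1/2},\qquad\Gamma:=\Big(\int g\Big)^2\sim\frac{(\log k)^{1/2}}k .$$
Put $G(t)=1[\sum t_l<\sigma]\prod g(t_l)$ and
$$J_i(G)=\int\Big(\int G\,dt_1\cdots dt_i\Big)^2dt_{i+1}\cdots dt_k.$$
Clearly $J_0\le1$ and $J_2\le\Gamma^2$. If $t_2,\dots,t_k$ are independent with density $g^2$, Markov's inequality shows that their sum is below $\sigma/2$ with probability $1-o(1)$. Hence $J_1\ge(1-o(1))\Gamma$. For large $k$, therefore,
$$kJ_1/J_0>1/\varepsilon,\qquad J_0J_2/J_1^2<1+\varepsilon.$$

For fixed $k$, these inequalities survive small $L^2$ perturbations of $G$ on the simplex $\{t_l>0,\ \sum t_l<\sigma\}$. So we may replace $G$ by a symmetric finite sum of products of smooth functions, each product supported in a box inside the simplex. Scale so that $J_0=1$, and put $F(t)=\int_{t_1}^\infty\cdots\int_{t_k}^\infty G$. Then $F$ is a profile of size $\sigma$, and $I_i(F)=J_i(G)$. ∎

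### Parameters

Fix a smooth $f_0$ supported in $[0,\delta/16]$ with $f_0(0)=1$, and put $C_1=\int_0^\infty(f_0')^2$.

For $j\ge1$ put $\varepsilon_j=1/(10j)$. Choose $0<\eta_j\le2^{-j}\delta/8$ so small that
$$C_2\,\eta_j^{-4}e^{-\delta/(8\eta_j)}\le\varepsilon_j/800,\tag{8}$$
where $C_2$ is the absolute implied constant in (11) below. Put $A_j=4^{2/\eta_j}/\eta_j$.

By Lemma 10 there is $k_j\ge2$ such that, for each $k\ge k_j$, we can fix a profile $F_{j,k}$ of size $\eta_j/2$ in $k$ variables with
$$I_0=1,\qquad kI_1\ge400jA_j/\varepsilon_j,\qquad I_2\le(1+\varepsilon_j)I_1^2.\tag{9}$$
Define $\theta(j,k)=I_1(F_{j,k})$.

### The measure

Let $H_1,\dots,H_J$ and $r\bmod W$ be as in Proposition 4. We use Section 6 with $H=\bigcup H_j$. Write $F_j=F_{j,|H_j|}$ as $\sum_\alpha\prod_{h\in H_j}f_{\alpha,h}(t_h)$, and define
$$\nu(n)=\Lambda_{f_0}(L_0(n))^2\prod_{j=1}^J\Big(\sum_\alpha\prod_{h\in H_j}\Lambda_{f_{\alpha,h}}(L_h(n))\Big)^2.$$
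On expanding the squares, $\nu$ becomes a finite sum of products of divisor sums of total level at most $X^{\delta/8+\sum\eta_j}\le X^{\delta/4}$. Lemmas 8 and 9 give
$$\langle\nu\rangle=(C_1+o(1))B_X^{-|H|-1}.$$

Let $\mathbf P$ be the probability measure with expectation $\mathbf EF=\langle\nu F\rangle/\langle\nu\rangle$. It is supported on $n\in[N,2N]$ with $n\equiv r\pmod W$. By the divisor bound, its atoms are at most $N^{-1+o(1)}$. We show that (a)–(c) hold for large $X$.

For $T\subset H_j$ with $|T|\in\{1,2\}$, let $\nu^T\ge0$ be obtained from $\nu$ by replacing $\Lambda_{f_{\alpha,h}}(L_h(n))$ with $f_{\alpha,h}(0)$ for each $h\in T$. Then
$$\nu(n)=\nu^T(n)\quad\text{whenever }P^-(L_h(n))\ge X^{\eta_j}\text{ for all }h\in T.$$
Let $\Psi_h$, $h\in T$, be divisor sums of level $X^{\delta/8}$, possibly long, with $B_X\mathsf M(\Psi_h)=O(1)$. Lemmas 8(i) and 9 give
$$\frac{\big\langle\nu^T\prod_{h\in T}\Psi_h(L_h)\big\rangle}{\langle\nu\rangle}=I_{|T|}(F_j)\prod_{h\in T}B_X\mathsf M(\Psi_h)+o(1).\tag{10}$$

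### Proof of (a) and (c)

If $L_0(n)$ is prime, then $\Lambda_{f_0}(L_0(n))=1$. If $h\in H_j$ and $L_h(n)$ is prime, then $\nu(n)=\nu^{\{h\}}(n)$. So Lemmas 8(ii) and 9 give
$$\mathbf P(L_0\text{ is prime})\to\frac1{(1+3\delta)C_1},\qquad\mathbf P(L_h\text{ is prime})\to\frac{\theta_j}{1+3\delta}.$$
For distinct $h,h'\in H_j$, use $1[L_h\text{ is prime}]\le\Lambda_{f_0}(L_h)^2$ and the same bound for $h'$. Then (10) gives
$$\mathbf P(L_h,L_{h'}\text{ are prime})\le C_1^2I_2(F_j)+o(1).$$
By (9), statements (a) and (c) hold with $c_0=1/(2C_1)$ and $C_0=2C_1^2$.

### Proof of (b)

Fix $j$, and write $\eta=\eta_j$, $\theta=\theta_j$ and $s=\delta/(8\eta)$. Let $\chi(m)=1[P^-(m)\ge X^\eta]$.

Apply the fundamental lemma to the primes in $(w,X^\eta)$. It gives divisor sums $\Theta^\pm$ of level $X^{\delta/8}$ such that $\Theta^-(m)\le\chi(m)\le\Theta^+(m)$ whenever $P^-(m)>w$, and
$$B_X\mathsf M(\Theta^\pm)=(1+O(e^{-s}))\,e^{-\gamma}/\eta+o(1).$$
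For two such arguments, indicated by subscripts, we have the vector sieve inequalities
$$\Theta^+_1\Theta^-_2+\Theta^-_1\Theta^+_2-\Theta^+_1\Theta^+_2\le\chi_1\chi_2\le\Theta^+_1\Theta^+_2 .$$
The lower bound follows from $(\Theta_1^+-\chi_1)(\Theta_2^+-\chi_2)\ge0$ and $\Theta^+\ge0$.

For $\Lambda\in\mathcal C_\eta$ put $\mathfrak m(\Lambda)=e^{-\gamma}\eta^{-1}\mathsf M(\Lambda)$. We have
$$|\mathsf M(\Lambda)|\le\prod_{X^\eta\le p\le X}(1+1/p)\ll1/\eta .$$
The functions $\Theta^\pm$ and $\Lambda$ involve disjoint sets of primes. Hence $\Theta^\pm\Lambda$ is a long divisor sum of level $X^{\delta/8}$, and $\mathsf M(\Theta^\pm\Lambda)=\mathsf M(\Theta^\pm)\mathsf M(\Lambda)$.

We claim that for $T\subset H_j$ with $|T|\in\{1,2\}$ and any $\Lambda_h\in\mathcal C_\eta$,
$$\mathbf E\prod_{h\in T}(\chi\Lambda_h)(L_h)=I_{|T|}(F_j)\Big(\prod_{h\in T}\mathfrak m(\Lambda_h)+O(\eta^{-4}e^{-s})\Big)+o(1),\tag{11}$$
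with an absolute implied constant. By linearity we may assume that the $\Lambda_h$ have nonnegative coefficients. The factors $\chi$ allow us to replace $\nu$ by $\nu^T$. Since $\nu^T\prod\Lambda_h(L_h)\ge0$, we may then insert the upper and lower bounds for $\chi$ or $\chi_1\chi_2$. Evaluating each resulting term by (10) proves (11).

Take $\Lambda_\star$ from Lemma 7. Put $\mathfrak m=\mathfrak m(\Lambda_\star)\ge1/20$ and $Z_h=(\chi\Lambda_\star)(L_h)$. By (8), (9) and (11), for large $X$ and distinct $h,h'\in H_j$,
$$\mathbf EZ_h\ge(1-\varepsilon_j)\theta\mathfrak m,\qquad\mathbf EZ_hZ_{h'}\le(1+2\varepsilon_j)\theta^2\mathfrak m^2.$$
The number $L_h(n)\le X^2$ has at most $2/\eta$ prime factors of size at least $X^\eta$. So $|Z_h|\le2^{2/\eta}\chi(L_h)$. Also, (11) with $\Lambda_h=1$ gives $\mathbf E\chi(L_h)\le\theta/\eta$. Hence $\mathbf EZ_h^2\le A_j\theta$.

Now let $S\subset H_j$ with $|S|\ge|H_j|/j$, and put $Z=\sum_{h\in S}Z_h$. By (9), $|S|\theta\mathfrak m^2\ge A_j/\varepsilon_j$. Therefore
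$$\mathbf EZ\ge(1-\varepsilon_j)|S|\theta\mathfrak m,\qquad\mathbf EZ^2\le(1+3\varepsilon_j)(|S|\theta\mathfrak m)^2 .$$
Since $\mathbf EZ\le\mathbf E(Z1_{Z>0})$, Cauchy–Schwarz gives
$$\mathbf P(Z>0)\ge\frac{(1-\varepsilon_j)^2}{1+3\varepsilon_j}\ge1-5\varepsilon_j=1-\frac1{2j}.$$

If $Z>0$, then $Z_h>0$ for some $h\in S$. We have $L_h(n)\le X^{1+4\delta}$ for large $X$. So by Lemma 7(i), either $L_h(n)\in\mathcal P_2$, or $p^2\mid L_h(n)$ for some prime $p\ge X^\eta$. The second alternative holds for only $O(NX^{-\eta}+N^{1/2})$ integers $n\in[N,2N]$. As the atoms are at most $N^{-1+o(1)}$, it has probability $o(1)$. This proves (b).

There are only finitely many pairs $(j,S)$, so one sufficiently large $X$ satisfies all the requirements. This proves Proposition 4, and with it Theorems 1 and 2. ∎

## 8. What remains open

Almost primes enter only through Proposition 4(b). Our proof of that statement relies on a sieve minorant, and the parity problem prevents such a minorant from isolating the primes.

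Three summands appear to need a further idea. Suppose that the integers with at most $r$ prime factors contain $B_1+B_2+B_3$, with all $B_i$ infinite. Then for one fixed $d\neq0$ and every $m$, infinitely many intervals of length $O_m(1)$ contain $m$ pairs $n,n+d$ of such integers. I know of no proof of this for any fixed $r$; compare [Ch].
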